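\documentclass{article}
\usepackage{fullpage}
\usepackage{mathtools, amssymb, amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{redrule}{Reduction Rule}

\newcommand{\Oh}{\mathcal{O}}
\DeclareMathOperator{\tw}{tw}

\title{Treewidth Obstructions Have Single-Exponential Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An obstruction for treewidth $k$ is a minor-minimal graph of treewidth greater than $k$. Lagergren [JCTB 1998] bounded the size of these graphs by $2^{2^{\Oh(k^5)}}$. For pathwidth and branchwidth one exponential is known to suffice, which leaves the question whether treewidth needs two, one, or none.

We show that the answer is one. Every obstruction for treewidth $k$ has $2^{\Oh(k^2\log k)}$ vertices, and some obstruction has $2^{\Omega(\sqrt{k})}$ vertices. The upper bound uses the language of the boundaried kernelization of Antipov and Kratsch [WG 2025]: we shrink boundaried subgraphs by explicit gluing-safe rules with polynomial thresholds, and never count equivalence classes. More generally, every graph with boundary $B$ has a minor on $(|B|+1)\cdot 2^{\Oh(k^2\log k)}$ vertices that is gluing equivalent to it for the property of having treewidth at most $k$.
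\end{abstract}

\section{Introduction}

We determine how large a forbidden minor for treewidth can be, up to the degree of the polynomial in the exponent. We use the language of \emph{boundaried kernelization}, a model of local preprocessing due to Antipov and Kratsch~\cite{AK25}. We begin with the background of the problem.

An \emph{obstruction for treewidth $k$} is a graph of treewidth greater than $k$ all of whose proper minors have treewidth at most $k$. For each $k$ there are finitely many obstructions~\cite{RS90}, and a graph has treewidth at most $k$ exactly if it contains none of them as a minor. Thus the size of the largest obstruction tells us how much of a graph may be needed to witness its exact treewidth. The obstructions have been listed for $k\le 3$~\cite{APC90}. For general $k$, Lagergren~\cite{Lag98} proved a size bound of $2^{2^{\Oh(k^5)}}$. As far as we know, no single-exponential upper bound and no superpolynomial lower bound has been published.

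Two related parameters are understood much better. Obstructions for pathwidth $k$ have size $2^{\Oh(k^4)}$~\cite{Lag98}, and some of them are trees with $\Theta(3^k)$ vertices~\cite{TUK94}. Excluded minors for matroids of branch-width $k\ge2$ have at most $(6^k-1)/5$ elements~\cite{GGRW03}. The second exponential for treewidth comes from the finite-index method. That method limits the \emph{height} of a tree decomposition of an obstruction by an exponential function, and a tree of this height can have doubly exponentially many nodes.

Antipov and Kratsch face a similar loss in protrusion replacement. They keep the notion of gluing equivalence, but replace the appeal to finite index by reduction rules that apply as soon as a boundaried part exceeds a polynomial size. They then recurse into the parts one at a time, each with its own small boundary. Our argument for obstructions has a similar shape.

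\paragraph{Our work.}
Our main result removes one exponential from Lagergren's bound.

\begin{theorem}\label{thm:upper}
Every obstruction for treewidth $k$ has at most $2^{\Oh(k^2\log k)}$ vertices.
\end{theorem}

The remaining exponential is necessary, so the largest obstruction has $2^{k^{\Theta(1)}}$ vertices.

\begin{theorem}\label{thm:lower}
For every $k\geq 23$ there is an obstruction for treewidth $k$ with at least $2^{\sqrt{k/3}-\Oh(\log k)}$ vertices.
\end{theorem}

We obtain Theorem~\ref{thm:upper} as the case $B=\emptyset$ of a statement about boundaried graphs (see Section~\ref{sec:strips} for the definitions). It gives the size guarantee of a linear boundaried kernel; we make no claim about running time.

\begin{theorem}\label{thm:boundaried}
Every boundaried graph $G_B$ has a $B$-minor with at most $(|B|+1)\cdot2^{\Oh(k^2\log k)}$ vertices that is gluing equivalent to $G_B$ for the property of having treewidth at most $k$.
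\end{theorem}

The proof alternates between two kinds of boundaried subgraphs. A \emph{strip} has two ends, and its cost is the space needed in the bags to move from one end to the other. A \emph{light set} is a part of the graph that can be attached to any bag containing its neighborhood. Two reduction rules show that a strip of cost $c$ is at most $k^{\Oh(k)}$ times larger than a largest light set with at most $c$ neighbors. Conversely, minimality forces a light set with $s$ neighbors to break into $\Oh(s)$ strips of cost essentially $s-1$. The recursion therefore ends after $k+1$ rounds.

\paragraph{Related work.}
The use of finite congruences to find obstructions goes back to Fellows and Langston~\cite{FL89} and to Lagergren and Arnborg~\cite{LA91}. Fellows and Jansen~\cite{FJ14} study the connection between obstruction size and kernelization. Ramachandramurthi~\cite{Ram97} showed that the \emph{number} of obstructions for treewidth grows superpolynomially.

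Several of our steps have predecessors. The induction on the order of a separation, and the choice between deleting and contracting an edge in Lemma~\ref{lem:light}, follow Geelen et al.~\cite{GGRW03}. Pulling a tree decomposition onto a linked separator is the argument behind lean decompositions~\cite{Tho90,BD02}; see also~\cite{KL23}. Reduction Rule~\ref{rr:light} rests on the familiar fact that two vertices joined by many disjoint paths share a bag~\cite{BJK13}. Shortening a graph along linked separators is also central in~\cite{Lag98}. What is new in Reduction Rule~\ref{rr:chain} is that one integer per piece, and linearly many pieces, suffice to make this safe.

\paragraph{Organization.}
Section~\ref{sec:prelim} collects standard facts. Section~\ref{sec:strips} recalls gluing and introduces strips. Theorems~\ref{thm:upper} and~\ref{thm:boundaried} are proved in Section~\ref{sec:upper}, and Theorem~\ref{thm:lower} in Section~\ref{sec:lower}. Section~\ref{sec:conclusion} lists open questions.

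\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs and separations.}
Graphs are finite and simple, and an integer $k\ge2$ is fixed throughout. We write $N(D)$ for the set of neighbors of $D$ outside $D$, and $N[D]=D\cup N(D)$. The graph $H+K_Z$ arises from $H$ by making $Z$ a clique.

A \emph{separation} of $H$ is a pair $(P,R)$ with $P\cup R=V(H)$ and no edge between $P\setminus R$ and $R\setminus P$. Its \emph{separator} is $P\cap R$ and its \emph{order} is $|P\cap R|$. It is an \emph{$(S,S')$-separation} if $S\subseteq P$ and $S'\subseteq R$. By Menger's theorem, the minimum order of an $(S,S')$-separation equals the maximum number of disjoint paths from $S$ to $S'$, where a path may be a single vertex. Each path of a maximum family meets the separator of a minimum $(S,S')$-separation exactly once. It runs in $P\setminus R$ before that vertex and in $R\setminus P$ after it. A set $Z$ is \emph{linked to} $S$ if there are $|Z|$ disjoint paths from $S$ to $Z$.

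\paragraph{Tree decompositions.}
We write a tree decomposition as $(T,W)$, with bags $W_t$. Given a subtree $T_0$ of $T$, the \emph{territory} $U_t$ of a node $t\in T_0$ is the union of the bags of all nodes whose closest node in $T_0$ is $t$. We use the following standard facts (cf.~\cite{Die17}).
\begin{itemize}
\item[(T1)] The nodes whose bags meet a connected subgraph form a subtree. A vertex in the territories of two distinct nodes $t,t'$ lies in every bag on the path from $t$ to $t'$.
\item[(T2)] Pairwise intersecting subtrees have a common node. In particular, every clique lies in a bag.
\item[(T3)] Deleting a vertex from all bags, or identifying the ends of an edge in all bags, gives a tree decomposition of the corresponding minor.
\item[(T4)] If $Z=V(G_1)\cap V(G_2)$ and $\tw(G_i+K_Z)\le k$ for $i=1,2$, then $\tw(G_1\cup G_2)\le k$.
\item[(T5)] A family of subtrees that covers each node at most $r$ times can be partitioned into $r$ families of pairwise disjoint subtrees.
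\end{itemize}

\begin{lemma}\label{lem:linked}
Let $\tw(H+K_S)\le k$, and let $(P,R)$ be a separation of $H$ with $S\subseteq P$ whose separator $Z$ is linked to $S$. Then $\tw(H[R]+K_Z)\le k$.
\end{lemma}
\begin{proof}
Each of the $|Z|$ paths meets $R$ only in its last vertex. Contracting the paths in $H+K_S$ shows that $H[R]+K_Z$ is a minor of $H+K_S$.
\end{proof}

\section{Boundaried graphs and strips}\label{sec:strips}

\subsection{Gluing equivalence}

We use the notation of~\cite{AK25}. A \emph{boundaried graph} $G_B$ is a graph $G$ with a set $B\subseteq V(G)$. For a second boundaried graph $F_B$, the graph $G\oplus F$ is the union of $G$ and $F$, taken to be disjoint outside $B$. We call $G_B$ and $G'_B$ \emph{gluing equivalent} if
\[
\tw(G\oplus F)\le k \iff \tw(G'\oplus F)\le k\qquad\text{for all }F_B .
\]
A reduction rule is \emph{gluing safe} if its output is gluing equivalent to its input.

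A \emph{$B$-minor} of $G_B$ is obtained by deleting edges, deleting vertices outside $B$, and contracting edges with at most one end in $B$. If a contracted edge has an end in $B$, the new vertex takes the place of that end. We call $G_B$ \emph{reduced} if no proper $B$-minor is gluing equivalent to it. If $G'$ is a $B$-minor of $G$, then $G'\oplus F$ is a minor of $G\oplus F$. Hence, for every proper $B$-minor $G'$ of a reduced $G_B$, there is an $F_B$ with
\begin{equation}\label{eq:reduced}
\tw(G'\oplus F)\le k<\tw(G\oplus F).
\end{equation}
In particular, $\tw(G')\le k$. Every obstruction for treewidth $k$ is reduced for $B=\emptyset$.

\begin{definition}
A set $D\subseteq V(G)\setminus B$ is \emph{light} if $\tw(G[N[D]]+K_{N(D)})\le k$.
\end{definition}

Note that a light set has at most $k+1$ neighbors.

\subsection{Strips and their cost}

\begin{definition}
A \emph{strip} $(H,X,X')$ is a graph $H$ with two sets $X,X'\subseteq V(H)$, its \emph{ends}. The vertices outside $X\cup X'$ are \emph{inner}. A \emph{sweep} is a tree decomposition of $H$ together with a path in its tree, the \emph{spine}, whose first bag contains $X$ and whose last bag contains $X'$. The \emph{load} of a sweep is the largest size of a bag on the spine. The \emph{cost} $c(H)$ is the least load of a sweep of width at most $k$, or $\infty$ if there is no such sweep.
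\end{definition}

We denote a strip by $H$ when its ends are clear. Let $Y(H)=X\cap X'$, and let $\lambda(H)$ be the maximum number of disjoint paths from $X$ to $X'$. By (T1), each such path meets every bag on the spine of every sweep, so
\[
|Y(H)|\le\lambda(H)\le c(H).
\]
The strip is \emph{balanced} if $|X|=|X'|=\lambda(H)$. In this case a maximum family of paths covers $X\cup X'$, and its single-vertex paths are the vertices of $Y(H)$. We say that $H$ is a strip \emph{of} $G_B$ if $H$ is a subgraph of $G$, no inner vertex lies in $B$, and $H$ contains all edges of $G$ at inner vertices.

A \emph{cut} of a strip is an $(X,X')$-separation. We write $(P,R)\preceq(P',R')$ if $P\subseteq P'$ and $R\supseteq R'$. The least cut $(X,V(H))$ and the greatest cut $(V(H),X')$ are called \emph{trivial}. The strip \emph{between} two cuts $(P,R)\preceq(P',R')$ is $(H[R\cap P'],\,P\cap R,\,P'\cap R')$.

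\begin{lemma}\label{lem:between}
Let $J$ be the strip between two cuts $C\preceq C'$ of a strip $H$ of $G_B$.
\begin{itemize}
\item[(a)] $J$ is a strip of $G_B$, its inner vertices are inner vertices of $H$, and $Y(J)\supseteq Y(H)$.
\item[(b)] The cuts of $J$ extend injectively to cuts $C^*$ of $H$ with the same separator and $C\preceq C^*\preceq C'$. The trivial cuts extend to $C$ and $C'$. In particular, $\lambda(J)\ge\lambda(H)$.
\item[(c)] Suppose that $C$ is the least cut or has order $\lambda(H)$, and that $C'$ is the greatest cut or has order $\lambda(H)$. Then $c(J)\le c(H)$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $C=(P,R)$ and $C'=(P',R')$. An inner vertex of $J$ lies outside $P\cup R'\supseteq X\cup X'$, and all its neighbors lie in $R\cap P'$. The set $Y(H)$ lies in the separator of every cut. This gives (a). For (b), extend $(P^*,R^*)$ to $(P\cup P^*,R^*\cup R')$; intersecting both sets with $V(J)$ recovers $(P^*,R^*)$.

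For (c), take $\lambda(H)$ disjoint paths from $X$ to $X'$. If $C$ has order $\lambda(H)$, contract the part of each path up to $P\cap R$ into its vertex in $P\cap R$. If $C'$ has order $\lambda(H)$, do the same with the parts from $P'\cap R'$ on. Then delete everything outside $J$. By (T3), this turns any sweep of $H$ into a sweep of $J$ without increasing the size of a bag.
\end{proof}

Strips also arise from the unbranched paths of a tree decomposition.

\begin{lemma}\label{lem:paths}
Let $H$ be a subgraph of $G$, and let $M\subseteq V(H)$ contain all vertices of $H$ that lie in $B$ or on an edge of $G$ outside $H$. Let $(T,W)$ be a tree decomposition of $H$ with a subtree $T_0$. Suppose that some nodes of $T_0$ are called special, including all nodes whose degree in $T_0$ is not two, and that their territories cover $M$. Then, for every path $t_1,\dots,t_r$ of non-special nodes of $T_0$, the triple $(H[U_{t_1}\cup\dots\cup U_{t_r}],W_{t_1},W_{t_r})$ is a strip of $G_B$.
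\end{lemma}
\begin{proof}
The rest of $T_0$ attaches to the path only at $t_1$ and $t_r$. By (T1), an inner vertex therefore lies in no territory of a node off the path. So it is not in $M$, and each of its edges belongs to $H$ and lies within some $U_{t_i}$.
\end{proof}

\section{Upper bounds}\label{sec:upper}

We first give two reduction rules. We then bound the size of strips in a reduced graph in terms of light sets, and the size of light sets in terms of strips.

\subsection{Reduction rules}

\begin{redrule}\label{rr:light}
Let $D$ be a nonempty light set such that any two vertices of $N(D)$ are joined by $k+2$ internally disjoint paths in $G-D$. Delete $D$.
\end{redrule}
\begin{proof}[Proof of gluing safeness]
Consider a tree decomposition of $(G-D)\oplus F$ of width at most $k$. If two vertices of $N(D)$ shared no bag, then the intersection of two adjacent bags would avoid and separate them. This is impossible, as the intersection has at most $k+1$ vertices. By (T2), some bag contains $N(D)$. Since $D$ is light, (T4) gives $\tw(G\oplus F)\le k$. The other direction is trivial.
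\end{proof}

\begin{lemma}\label{lem:components}
Let $G_B$ be reduced and let $Y\subseteq V(G)$ with $|Y|\le k+1$. Then at most $(k+2)\binom{k+1}{2}+1$ components of $G-Y$ are disjoint from $B$.
\end{lemma}
\begin{proof}
For each pair of vertices in $Y$, mark $k+2$ such components adjacent to both, or all of them if there are fewer. Suppose that two such components $D,D'$ stay unmarked. Any two vertices of $N(D)$ are joined by $k+2$ internally disjoint paths through marked components. By~\eqref{eq:reduced}, the graph $G-D'$ has a tree decomposition of width at most $k$, and as above one of its bags contains $N(D)$. So $D$ is light and Reduction Rule~\ref{rr:light} applies, a contradiction.
\end{proof}

The second rule shortens a sequence of strips that have the same cost.

\begin{definition}
Strips $(H_j,X_{j-1},X_j)$, for $1\le j\le n$, form a \emph{uniform chain} of length $n$ if there are a set $Y$ and an integer $c$ such that:
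\begin{itemize}
\item[(i)] for $j<n$, the graphs $H_1\cup\dots\cup H_j$ and $H_{j+1}\cup\dots\cup H_n$ share exactly the vertices of $X_j$;
\item[(ii)] each $H_j$ is balanced, with $Y(H_j)=Y$ and $c(H_j)=c$;
\item[(iii)] each $H_j-Y$ has a component $L_j$ that contains $(X_{j-1}\cup X_j)\setminus Y$ and is adjacent in $H_j$ to every vertex of $Y$.
\end{itemize}
The \emph{union} of the chain is the strip $(H_1\cup\dots\cup H_n,X_0,X_n)$.
\end{definition}

The union has cost at most $c$, because we can join the spines of optimal sweeps of the $H_j$ end to end. If $|i-j|\ge2$, then $H_i$ and $H_j$ share only the vertices of $Y$, so $L_i$ and $L_j$ are disjoint. Fix a maximum family of disjoint paths between the ends of each $H_j$. The paths that avoid $Y$ concatenate to disjoint paths from $X_0\setminus Y$ to $X_n\setminus Y$, which we call \emph{lanes}. Each lane meets each $X_j$ exactly once, and the lanes cover $X_j\setminus Y$. There may be no lanes at all.

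\begin{redrule}\label{rr:chain}
Suppose that the union $H$ of a uniform chain of length $n=8k+10$ is a strip of $G_B$. Replace $H$ by $H^-=H_1\cup\dots\cup H_{n-1}$, where each vertex of $X_{n-1}\setminus Y$ is identified with the vertex of $X_n$ on its lane.
\end{redrule}
\begin{proof}[Proof of gluing safeness]
The result $G^-$ is a proper $B$-minor of $G$: contract the lanes within $H_n$ and delete what else is left of $H_n$. So it suffices to turn a tree decomposition $(T,W)$ of $G^-\oplus F$ of width at most $k$ into one of $G\oplus F$. We look for an edge of $T$ with enough room to insert a sweep of all of $H$.

\emph{Three pieces in a row.}
Let $T_j$ be the subtree of nodes whose bags meet $L_j$. The $4k+5$ sets $L_j$ with odd $j\le n-1$ are disjoint, so each node lies in at most $k+1$ of their subtrees. By (T5), five of these subtrees are pairwise disjoint. Contract each of the five to a node, and consider the minimal subtree containing these nodes. If it has at least three leaves, choose three leaves. Otherwise it is a path, and by the Erd\H{o}s--Szekeres theorem we can choose three of the five nodes whose indices are monotone along it.

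In both cases we obtain indices $p<j<q$ such that $T_p$ avoids the shortest path from $T_j$ to $T_q$, and $T_q$ avoids the shortest path from $T_j$ to $T_p$. Let $Q$ be the shortest path in $T$ from $T_p$ to $T_q$, with ends $s\in T_p$ and $t\in T_q$. Then every path from $T_p$ to $T_j$ contains $s$, and every path from $T_q$ to $T_j$ contains $t$.

\emph{An edge with room.}
Call the strip $(H_{p+1}\cup\dots\cup H_{q-1},X_p,X_{q-1})$ the \emph{middle}, and let $M$ be its vertex set. Every vertex of $Y$ has neighbors in $L_p$ and $L_q$, so it lies in every bag on $Q$. The part of a lane from $X_p$ to $X_{j-1}$ meets $L_p$ and $L_j$, and hence it meets $W_s$. Likewise, the part from $X_j$ to $X_{q-1}$ meets $W_t$.

Restrict the bags to $M$, contract these parts into $X_{j-1}$ and $X_j$, and delete everything outside $H_j$. This yields a sweep of $H_j$ with spine $Q$ and width at most $k$. As $c(H_j)=c$, some node $r\in Q$ satisfies $|W_r\cap M|\ge c$ in the original decomposition. Let $e=r^-r^+$ be an edge of $Q$ incident with $r$, with $r^-$ closer to $s$, and put
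\[
R=(W_{r^-}\cap W_{r^+})\setminus M .
\]
Then $|R|\le k+1-c$. Call the component of $T-e$ that contains $T_p$ \emph{left}, and the one that contains $T_q$ \emph{right}.

\emph{Replacing the middle.}
Let $G^*$ arise from $G^-\oplus F$ by replacing the middle with a fresh copy of $H$, attached as follows. The set $Y$ is shared. The copy of a vertex of $X_0\setminus Y$ is identified with the vertex of $X_p$ on its lane. The copy of a vertex of $X_n\setminus Y$ is identified with the vertex of $X_{q-1}$ on its lane. Contracting the lanes within $H_1\cup\dots\cup H_p$ and within $H_q\cup\dots\cup H_{n-1}$ shows that $G\oplus F$ is a minor of $G^*$.

It remains to decompose $G^*$, starting from $(T,W)$. Consider the part of a lane from $z\in X_p$ to $z'\in X_{q-1}$. The nodes whose bags meet this part form a subtree containing $e$. The vertex $z\in L_p$ occurs only on the left, and $z'\in L_q$ occurs only on the right. Replace the vertices of the part by $z$ in all left bags and by $z'$ in all right bags. Do this for every lane, and delete the remaining inner vertices of the middle.

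No bag has grown, and every remaining vertex still occupies a subtree. The bag of $r^-$ now contains $X_p$, the bag of $r^+$ contains $X_{q-1}$, and the two intersect in $R\cup Y$. Take a sweep of the copy of $H$ with load at most $c$ and width at most $k$, and add $R$ to the bags on its spine. Remove $e$, and join $r^-$ to the first and $r^+$ to the last node of the spine. This is a tree decomposition of $G^*$ of width at most $k$.
\end{proof}

\subsection{The size of strips}

For the rest of this section $G_B$ is reduced, so neither rule applies. Put
\[
\kappa=(k+2)^3,\qquad K=12(k+2)^4,\qquad \Lambda=K^{3k+4}.
\]

\begin{lemma}\label{lem:strip}
Let $H$ be a strip of $G_B$ of finite cost, and let $\beta\ge0$. Suppose that $|D|\le\beta$ for every light set $D$ of inner vertices of $H$ with $|N(D)\cup Y(H)|\le c(H)$. Then $|V(H)|\le\Lambda\,(\beta+k+1)$.
\end{lemma}
\begin{proof}
Define the \emph{potential}
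\[
\Phi(H)=3c(H)-\lambda(H)-|Y(H)|\ \in\ \{0,\dots,3k+3\}.
\]
We prove $|V(H)|\le K^{\Phi(H)+1}(\beta+k+1)$ by induction on $\Phi(H)$. Write $c,\lambda,Y$ for the parameters of $H$, and let $g=K^{\Phi(H)}(\beta+k+1)$.

Call a strip $J$ of $G_B$ a \emph{part} if its inner vertices are inner vertices of $H$ and $c(J)+|Y\setminus Y(J)|\le c$. Parts inherit the hypothesis on $\beta$. So, by induction,
\begin{equation}\label{eq:induction}
\text{every part $J$ with $\Phi(J)<\Phi(H)$ has at most $g$ vertices.}
\end{equation}
For $\Phi(H)=0$ this holds vacuously.

A strip of finite cost whose two trivial cuts coincide has at most $k+1\le g$ vertices, so assume that those of $H$ differ. Take a maximal sequence of cuts $C_0\prec C_1\prec\dots\prec C_n$ of $H$ in which $C_0$ and $C_n$ are the trivial cuts and all others have order $\lambda$. Call the strips between consecutive cuts \emph{elementary}. Their union is $H$.

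\emph{Every elementary strip $J$ has at most $3g$ vertices.}
By Lemma~\ref{lem:between}, $J$ is a part with $Y(J)\supseteq Y$. By Lemma~\ref{lem:between}(b) and maximality, every nontrivial cut of $J$ has order greater than $\lambda$. Take an optimal sweep of $J$, with spine $t_1,\dots,t_r$, and let $U_i$ be the territory of $t_i$ with respect to the spine. The set $D=U_i\setminus W_{t_i}$ consists of inner vertices and satisfies $N(D)\cup Y\subseteq W_{t_i}$. The sweep shows that $D$ is light. Hence $|U_i|\le\beta+c\le g$.

For $0<i<r$, let $E_i$ be the cut $(U_1\cup\dots\cup U_i,\;U_{i+1}\cup\dots\cup U_r)$ of $J$. Let $E_0$ and $E_r$ be the least and the greatest cut of $J$. The strip between $E_{i-1}$ and $E_i$ has vertex set $U_i$. If all $E_i$ are trivial, then $V(J)=U_i$ for some $i$, and we are done.

Otherwise, let $E_a$ and $E_b$ be the first and the last nontrivial one, and let $J'$ be the strip between them. Then $E_{a-1}$ is the least cut and $E_{b+1}$ is the greatest, so
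\[
V(J)=U_a\cup V(J')\cup U_{b+1}.
\]
Restricting the sweep to $J'$, with spine $t_a,\dots,t_{b+1}$, shows $c(J')\le c$. Also $Y(J')\supseteq Y$. Every cut of $J'$ extends to a nontrivial cut of $J$, so $\lambda(J')>\lambda$. Thus $J'$ is a part of smaller potential than $H$, and \eqref{eq:induction} gives $|V(J)|\le3g$.

\emph{Grouping into blocks.}
Go through the elementary strips between $C_1$ and $C_{n-1}$ in order and collect them into \emph{blocks}, closing a block as soon as it has more than $(\kappa+1)g$ vertices. Each block, and the possible remainder, has at most $(\kappa+4)g$ vertices. We claim that the blocks form a uniform chain. Condition (i) is clear.

Let $J$ be a block. By Lemma~\ref{lem:between}, it is balanced, with $\lambda(J)=\lambda$, $c(J)\le c$ and $Y(J)\supseteq Y$. Fix $\lambda$ disjoint paths between its ends. At most $k+1$ components of $J-Y(J)$ contain one of these paths. All other components consist of inner vertices, so they are components of $G-Y(J)$ disjoint from $B$. By Lemma~\ref{lem:components}, there are at most $\kappa$ components in total. As $|Y(J)|\le g$, some component $L$ has more than $g$ vertices.

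Let $J_L$ be the strip obtained by restricting $J$ and its ends to $N_J[L]$. Each fixed path is contained in $N_J[L]$ or disjoint from it. Let $\delta$ be the number of paths disjoint from it. These paths meet every spine bag of every sweep of $J$, and they include the vertices of $Y(J)\setminus N_J(L)$. Therefore
\[
c(J_L)\le c(J)-\delta,\qquad \lambda(J_L)=\lambda-\delta,\qquad |Y(J)\setminus Y(J_L)|\le\delta .
\]
It follows that $J_L$ is a part and that
\[
\Phi(J_L)\le 3c(J)-\lambda-|Y(J)|-\delta\le\Phi(H).
\]
Since $J_L$ has more than $g$ vertices, \eqref{eq:induction} forces equality. So $c(J)=c$, $Y(J)=Y$ and $\delta=0$. This gives conditions (ii) and (iii), and proves the claim.

Reduction Rule~\ref{rr:chain} does not apply, so there are at most $8k+9$ blocks. Adding the remainder and the first and last elementary strip, we get $|V(H)|\le(8k+10)(\kappa+4)g+6g\le Kg$.
\end{proof}

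\subsection{The size of light sets}

Let $b(s)$ be the largest size of a light set with at most $s$ neighbors. By Reduction Rule~\ref{rr:light}, $b(0)=0$. The next lemma avoids the second exponential: it covers a light set by the territories of a tree with at most $s$ leaves.

\begin{lemma}\label{lem:light}
For $1\le s\le k+1$ we have $b(s)+k+1\le32(k+2)\,\Lambda\,\bigl(b(s-1)+k+1\bigr)$.
\end{lemma}
\begin{proof}
Let $A$ be a light set whose neighborhood $S=N(A)$ has size exactly $s$, and let $H=G[A\cup S]$. Then $\tw(H+K_S)\le k$. Put
\[
\alpha=b(s-1)+s,\qquad \beta=2\alpha+s .
\]

\emph{Step 1: Every $D\subseteq A$ with $|N(D)|<s$ has at most $\alpha$ vertices.}
Take an $(S,N[D])$-separation $(P,R)$ of $H$ of minimum order. Its order is at most $|N(D)|<s$, and its separator is linked to $S$. By Lemma~\ref{lem:linked}, the set $R\setminus P$ is light. Hence $|D|\le|R|\le\alpha$.

\emph{Step 2: Deleting or contracting an edge.}
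Fix an edge $f=uv$ with $u\in A$. We claim that at least one of the following holds.
\begin{itemize}
\item[(D)] Every $D\subseteq A$ with $|N_{G-f}(D)|<s$ has at most $\beta$ vertices.
\item[(C)] Every $D\subseteq A\setminus\{u,v\}$ with $|N(D)\cup\{u,v\}|\le s$ has at most $\beta$ vertices.
\end{itemize}
Suppose that $D_1$ violates (D) and $D_2$ violates (C). Let $Z_1=N_{G-f}(D_1)$ and $Z_2=N(D_2)\cup\{u,v\}$, and let $E_i=V(H)\setminus(D_i\cup Z_i)$. For $I_1\in\{D_1,E_1\}$ and $I_2\in\{D_2,E_2\}$, the set $I_1\cap I_2$ contains no end of $f$. So its neighbors in $H$ lie in
\[
Z(I_1,I_2)=(Z_1\cap Z_2)\cup(Z_1\cap I_2)\cup(I_1\cap Z_2).
\]
Moreover,
\[
|Z(D_1,D_2)|+|Z(E_1,E_2)|=|Z(D_1,E_2)|+|Z(E_1,D_2)|=|Z_1|+|Z_2|\le2s-1 .
\]
The sets $D_1\cup D_2$, $Z(E_1,E_2)$ and $E_1\cap E_2$ partition $V(H)$, so $N(D_1\cup D_2)\subseteq Z(E_1,E_2)$. Since $|D_1\cup D_2|>\alpha$, Step~1 gives $|Z(E_1,E_2)|\ge s$. Hence $|Z(D_1,D_2)|<s$, and so $|D_1\cap D_2|\le\alpha$. Also, one of $Z(D_1,E_2)$ and $Z(E_1,D_2)$ has fewer than $s$ vertices, so $|D_1\cap E_2|\le\alpha$ or $|E_1\cap D_2|\le\alpha$. Thus $D_1$ or $D_2$ has at most $2\alpha+s=\beta$ vertices, a contradiction.

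If (D) holds, let $G'=G-f$ and $H'=H-f$. Otherwise let $G'=G/f$ and $H'=H/f$, and call the new vertex $w$; if $v\in S$, then $w$ takes the place of $v$. In both cases $\tw(H'+K_S)\le k$. Choose $F$ as in~\eqref{eq:reduced}, and write $\hat G=G\oplus F$ and $\hat G'=G'\oplus F$. As $A$ avoids $B$, gluing adds no edges at $A$.

\emph{Step 3: A decomposition with small bags.}
Consider all pairs of a tree decomposition $(T,W)$ of $\hat G'$ of width at most $k$ and a subtree $T_0$ whose bags cover $S$. Write $W'_t=W_t\cap V(H')$, and choose a pair that minimizes $\sum_{t\in T_0}|W'_t|$. We claim that for every $t\in T_0$, the set $W'_t$ is linked to $S$ in $H'$ and $|W'_t|<s$.

Let $(P,R)$ be any $(S,W'_t)$-separation of $H'$ of minimum order, with separator $Z$. Take $|Z|$ disjoint paths from $S$ to $W'_t$. Contract the part of each path from $Z$ on into its vertex in $Z$, and delete the rest of $R\setminus P$. We call this \emph{pulling along} $(P,R)$. By (T3), it turns $(T,W)$ into a tree decomposition of $\hat G'-(R\setminus P)$. No set $W'_{t'}$ increases in size, the bags of $T_0$ still cover $S$, and $W'_t$ becomes $Z$.

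By Lemma~\ref{lem:linked}, we can attach at $t$ a decomposition of $H'[R]+K_Z$ of width at most $k$. This is again a decomposition of $\hat G'$, with the same subtree $T_0$. By minimality $|Z|=|W'_t|$, so $W'_t$ is linked to $S$. In particular $|W'_t|\le s$. If equality held, then contracting the $s$ paths would show that $(\hat G-A)+K_S$ is a minor of $\hat G'+K_{W_t}$. The latter graph has treewidth at most $k$. As $A$ is light, (T4) would give $\tw(\hat G)\le k$, contrary to the choice of $F$.

\emph{Step 4: Returning to $H$.}
For $t\in T$, let $V_t$ be $W'_t$ with $w$, if present, replaced by $u$ and $v$. Then $(T,V)$ is a tree decomposition of $H-f$, and in the contraction case even of $H$. For $t\in T_0$, Step~3 gives
\begin{equation}\label{eq:bags}
|V_t|<s\quad\text{if }w\notin W_t,\qquad\qquad |V_t|\le s\text{ and }u,v\in V_t\quad\text{if }w\in W_t ,
\end{equation}
where the second alternative occurs only in the contraction case.

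We claim that $V_t$ is linked to $S$ in $H$ for all $t\in T_0$. If $w\notin W_t$, the paths of Step~3 lift to $H$. Suppose that $w\in W_t$ and that $V_t$ is not linked to $S$. Take an $(S,V_t)$-separation $(P,R)$ of $H$ of minimum order, with separator $Z$. Then $|Z|\le|V_t|-1=|W'_t|$. As $u,v\in R$, contracting $f$ turns $(P,R)$ into an $(S,W'_t)$-separation of $H'$, whose order is at least $|W'_t|$ by Step~3. So this separation has minimum order, and at most one of $u,v$ lies in $Z$.

Pulling along it yields a decomposition of width at most $k$ of a graph that contains $\hat G-(R\setminus P)$ as a subgraph, with $Z$ inside one bag. By Lemma~\ref{lem:linked}, applied in $H$, also $\tw(H[R]+K_Z)\le k$. Now (T4) gives $\tw(\hat G)\le k$, a contradiction.

\emph{Step 5: Counting.}
For each vertex of $S$ choose a node of $T_0$ whose bag contains it, and shrink $T_0$ to the minimal subtree containing these nodes. Let $U_t$ denote the territories in $(T,V)$ with respect to the new $T_0$. Call \emph{special} the chosen nodes, the nodes of degree at least three in $T_0$, and, for each of $u$ and $v$, one node whose territory contains it. There are at most $2s+2$ special nodes, and the other nodes of $T_0$ form at most $2s+1$ paths. The territories cover $V(H)$.

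Let $t$ be special and let $D=U_t\setminus V_t$, a subset of $A$. In the deletion case $N_{G-f}(D)\subseteq V_t$, and (D) applies. In the contraction case $N(D)\subseteq V_t$, and by~\eqref{eq:bags} either Step~1 or (C) applies. So $|U_t|\le\beta+s$.

Let $t$ be non-special. By (T1), the set $U_t\setminus V_t$ avoids $S\cup\{u,v\}$. So $V_t$ separates $S$ from $U_t$ in $H$, and Step~4 together with Lemma~\ref{lem:linked} gives
\begin{equation}\label{eq:territory}
\tw(H[U_t]+K_{V_t})\le k .
\end{equation}
Split each path of non-special nodes into at most three subpaths, such that on each subpath either all or none of the bags $W_t$ contain $w$. Lemma~\ref{lem:paths}, applied to $H-f$ with $M=S\cup\{u,v\}$, turns each subpath into a strip $J$ of $G_B$. Its inner vertices lie in $A\setminus\{u,v\}$. By~\eqref{eq:territory}, its cost is at most the largest size of a bag $V_t$ on the subpath.

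By~\eqref{eq:bags}, either $c(J)<s$, or we are in the contraction case with $c(J)\le s$ and $u,v\in Y(J)$. The hypothesis of Lemma~\ref{lem:strip} holds for $\beta$, by Step~1 in the first situation and by (C) in the second. Hence $|V(J)|\le\Lambda(\beta+k+1)$.

We have covered $A$ by at most $(2s+2)+3(2s+1)=8s+5$ sets of size at most $\Lambda(\beta+k+1)$. The lemma follows, because $8s+5\le8k+13$ and $\beta+k+1\le4(b(s-1)+k+1)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:upper} and~\ref{thm:boundaried}]
Every boundaried graph has a gluing-equivalent $B$-minor that is reduced, and obstructions are reduced for $B=\emptyset$. So it suffices to bound the size of a reduced $G_B$. Let $\gamma=b(k+1)+k+1$. By Lemma~\ref{lem:light} and $b(0)=0$,
\[
\gamma\le(k+1)\bigl(32(k+2)\Lambda\bigr)^{k+1}=2^{\Oh(k^2\log k)} .
\]
If $G$ has no edges, then $V(G)=B$ by Reduction Rule~\ref{rr:light}. Otherwise fix an edge $f=uv$. By~\eqref{eq:reduced}, the graph $G-f$ has a tree decomposition $(T,W)$ of width at most $k$. Choose a node for each vertex of $M=B\cup\{u,v\}$ whose bag contains it, and let $T_0$ be the minimal subtree containing these nodes. Call the chosen nodes and the nodes of degree at least three in $T_0$ special. There are at most $2|M|$ of them, and the other nodes of $T_0$ form fewer than $2|M|$ paths.

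For a special node $t$, the set $U_t\setminus W_t$ avoids $M$ and is light, so $|U_t|\le\gamma$. By Lemma~\ref{lem:paths}, each of the paths gives a strip of $G_B$, and $(T,W)$ shows that its cost is finite. By Lemma~\ref{lem:strip} with $\beta=b(k+1)$, the strip has at most $\Lambda\gamma$ vertices. Altogether $|V(G)|\le4(|B|+2)\Lambda\gamma$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

We construct strips with exponentially many edges, each of which is needed to keep the cost high. The recursive step combines two copies of the previous strip. A sweep can dispose of either copy by hanging it off the spine, but it then has to move through the other one.

For $h\ge0$ let
\[
z_h=2h+2,\qquad p_h=h^2+h+8 .
\]
Then $p_{h+1}=p_h+z_h$, and $p_h\ge2z_h+2$ because $(h-1)(h-2)\ge0$.

\begin{lemma}\label{lem:gadget}
For every $h\ge0$ there is a strip $(H,X,Z)$ with $2^h$ distinguished edges, whose ends are disjoint cliques of sizes $|X|=p_h+1-z_h$ and $|Z|=z_h$, such that:
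\begin{itemize}
\item[(a)] there are $z_h$ disjoint paths from $X$ to $Z$;
\item[(b)] $H+K_{X\cup Z}$ has a tree decomposition with bags of size at most $3p_h$;
\item[(c)] every sweep of $H$, of any width, has load greater than $p_h$;
\item[(d)] for every distinguished edge $uv$, the strip $H-uv$ has a sweep with load at most $p_h$ and bags of size at most $3p_h$, in which $u$ and $v$ occur at adjacent nodes.
\end{itemize}
\end{lemma}
\begin{proof}
For $h=0$, let $H=K_9$ with $|X|=7$ and $|Z|=2$, and distinguish one edge $uv$ with $u\in X$ and $v\in Z$. Properties (a) and (b) are clear. For (c), some bag contains $V(H)$, and so does the bag of the closest node on the spine. For (d), use the two bags $V(H)\setminus\{v\}$ and $V(H)\setminus\{u\}$.

Now write $p=p_h$ and $z=z_h$, and take disjoint copies $(H^i,X^i,Z^i)$, $i=1,2$, of the strip for $h$. We build the strip $(H,X,Z)$ for $h+1$ as follows.
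\begin{itemize}
\item Extend each $X^i$ by $z-2$ new vertices to a clique $C^i$ of size $p-1$.
\item Add a new clique $X$ of size $p-1$, and join it to each $C^i$ by a perfect matching. Since $p-1\ge2z$, we can choose the matchings so that the first vertices of the $2z$ paths from (a) in the two copies have distinct partners in $X$.
\item Add a set $Z$ of $z+2$ new vertices, and make $Z^1\cup Z^2\cup Z$ a clique.
\end{itemize}
The distinguished edges are those of the two copies. The ends have the required sizes.

(a) There are $2z\ge z+2$ disjoint paths from $X$ to $Z^1\cup Z^2$, and $z+2$ of them extend to $Z$.

(b) Take the bag $X\cup C^1\cup C^2\cup Z^1\cup Z^2\cup Z$, of size $3(p+z)-1$, and attach the decompositions from (b) for the two copies.

(c) Consider a sweep, and order its spine from first to last node. Choose nodes $a_1,a_2,d$ whose bags contain the cliques $C^1$, $C^2$ and $Z^1\cup Z^2\cup Z$. Let $m_1,m_2,r$ be the spine nodes closest to them. By symmetry assume $m_1\le m_2$. By (T1), we have $Z\subseteq W_r$, and each of the $p-1$ matching edges between $X$ and $C^2$ meets every spine bag up to $m_2$. If $r\le m_2$, then $|W_r|\ge(p-1)+(z+2)>p+z$.

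So let $m_2<r$. The path from $a_1$ to $d$ contains the spine from $m_2$ to $r$. By (a), every bag on this part of the spine contains at least $z$ vertices of $H^1$. Restrict the decomposition to $H^2$. Add $X^2$ to the bags on the path from $a_2$ to $m_2$, and add $Z^2$ to the bags on the path from $d$ to $r$. This is a sweep of $H^2$ whose spine runs from $m_2$ to $r$. By induction, some node $q$ on it has a bag with at least $p+1$ vertices.

The original bag $W_q$ has at least $p+1$ vertices outside $H^1$ as well. Indeed, if $q=m_2$, then for each added vertex its partner in $X$ lies in $W_q$. If $q=r$, then at most $z$ vertices were added, while $Z\subseteq W_q$. At the other nodes of this spine nothing was added. Hence $|W_q|\ge p+1+z$.

(d) By symmetry let $uv$ lie in $H^2$. The spine starts with the bag $X\cup Z^1$. To it we attach, off the spine, the bag $X\cup C^1\cup Z^1$, followed by the decomposition of $H^1$ from (b). Along the spine we then repeatedly add a vertex of $C^2$ and remove its partner in $X$, until we reach the bag $C^2\cup Z^1$. Next comes the sweep of $H^2-uv$ from (d), with $Z^1$ added to its spine bags. The spine ends with the bag $Z^1\cup Z^2\cup Z$, of size $3z+2\le p+z$. Every spine bag has at most $p+z$ vertices, and every bag has at most $3(p+z)$.
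\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $h$ be the largest integer with $3p_h\le k+1$. Then $h\ge0$ and $h=\sqrt{k/3}-\Oh(1)$. Take the strip $(H,X,Z)$ from Lemma~\ref{lem:gadget}. Obtain $G$ by adding a clique $R$ of size $k+1-p_h$ that is completely joined to $X\cup Z$.

Every tree decomposition of $G$ has a bag containing $X\cup R$ and a bag containing $Z\cup R$. All bags on the path between them contain $R$, and by Lemma~\ref{lem:gadget}(c) one of them contains more than $p_h$ vertices of $H$. So $\tw(G)>k$.

Let $e=uv$ be a distinguished edge. Adding $R$ to the spine bags of the sweep from Lemma~\ref{lem:gadget}(d) shows $\tw(G-e)\le k$. Since $u$ and $v$ occur at adjacent nodes, identifying them in all bags also shows $\tw(G/e)\le k$.

Now let $G_0$ be an obstruction for treewidth $k$ that is a minor of $G$. Fix branch sets for $G_0$ in $G$, and one representing edge of $G$ for each edge of $G_0$. If a distinguished edge $e$ were not a representing edge, then $G_0$ would be a minor of $G/e$ or of $G-e$, which is impossible. So $G_0$ has at least $2^h$ edges. Deleting a vertex from $G_0$ leaves treewidth at most $k$, so $\tw(G_0)\le k+1$, and therefore $|E(G_0)|\le(k+1)|V(G_0)|$. Hence $|V(G_0)|\ge2^h/(k+1)$.
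\end{proof}

\section{Conclusion}\label{sec:conclusion}

The largest obstruction for treewidth $k$ has $2^{k^{\Theta(1)}}$ vertices. One consequence is that all obstructions can be listed by exhaustive search in time $2^{2^{\Oh(k^2\log k)}}$. The upper bound comes from two gluing-safe rules with polynomial thresholds, together with a recursion that treats each light set separately with its own boundary.

We do not determine the exponent, which lies between $\Omega(\sqrt k)$ and $\Oh(k^2\log k)$. In the upper bound, the potential of Lemma~\ref{lem:strip} is reset in each of the $k+1$ rounds. Is there one potential of range $\Oh(k)$ that serves both recursions? In the lower bound, each doubling widens the end $Z$ by two vertices, and the next doubling pays for all of $Z$. Can this be avoided, so as to reach $2^{\Omega(k)}$?

It would also be interesting to know whether the number of obstructions is doubly exponential, and how quickly the minor in Theorem~\ref{thm:boundaried} can be computed.

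\end{document}
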